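\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[paper=a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cd}{{\cc^2}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\inv}{^{-1}}
\newcommand{\jstar}{J^*}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\newtheorem{conjecture}[prop]{Conjecture}

\begin{document}

\title[Expansivity and hyperbolicity for automorphisms of $\cd$]{Expansivity and hyperbolicity for polynomial automorphisms of $\cd$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex Hénon map is uniformly hyperbolic if and only if it is expansive around the closure of its saddle points. This gives a short proof of the theorem of Bedford and Dujardin that hyperbolicity is preserved by topological conjugacy, and removes their assumption on the Jacobian.
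\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Hyperbolicity is a condition on derivatives, which a homeomorphism has no evident reason to respect. Following Bedford and Dujardin \cite{BD}, we consider the following question.

\begin{question}\label{q:main}
Can the hyperbolicity of a complex Hénon map be recognized from its topological dynamics?
\end{question}

A \emph{complex Hénon map} is a polynomial automorphism $f$ of $\cd$ of dynamical degree at least $2$, that is, with non-trivial dynamics. Its Jacobian is constant, and $f$ is \emph{dissipative} or \emph{conservative} if the modulus of this constant is less than $1$ or equal to $1$. Let $J^\pm$ be the set of points near which $(f^{\pm n})_{n\geq 0}$ is not a normal family, and let $J=J^+\cap J^-$. The closure of the set of saddle periodic points is a compact invariant subset of $J$, denoted by $\jstar$.

A compact invariant set is \emph{hyperbolic} if it carries a continuous invariant splitting $\cd=E^s\oplus E^u$ such that $E^s$ is uniformly exponentially contracted by $Df$, and $E^u$ by $Df\inv$. The map $f$ is \emph{hyperbolic} if $J$ is a hyperbolic set. In that case $J=\jstar$ \cite{BS1}.

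\subsection{Rational maps and real diffeomorphisms}
For rational maps of the sphere, the analogous question has a positive answer, because hyperbolicity can be read from the critical orbits (see \cite[\S 1.2]{BD}). For real diffeomorphisms the answer is negative: a non-Anosov diffeomorphism of the $2$-torus can be conjugate to an Anosov one \cite{Katok}, even by a bi-Hölder homeomorphism \cite{Gogolev}. So a positive answer for Hénon maps has to rely on complex analysis, although there are no critical points to work with.

\subsection{The conjecture of Bedford and Dujardin}
Let $f_0$ and $f_1$ be complex Hénon maps, whose Julia sets we label by the same indices. We say that they are \emph{conjugate near $\jstar$} if there are neighborhoods $N_i$ of $\jstar_i$ and a homeomorphism $\phi:N_0\to N_1$ which conjugates $f_0$ to $f_1$. As usual, this means that each of the relations $\phi\circ f_0=f_1\circ\phi$ and $\phi\inv\circ f_1=f_0\circ\phi\inv$ holds wherever it is defined.\footnote{Only the first relation is displayed in \cite{BD}. The conjugacy is used there in both directions, starting with the comparison of entropies in \cite[Prop.~3.1]{BD}.}

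\begin{conjecture}[{\cite[Conj.~1.4]{BD}}]\label{conj:main}
If $f_0$ is hyperbolic, and $f_0$ and $f_1$ are conjugate near $\jstar$, then $f_1$ is hyperbolic.
\end{conjecture}

The main theorem of \cite{BD} (Theorem 3.6 there) establishes this when $f_1$ is dissipative. The conservative case is obtained there for Hölder continuous $\phi$, and is left open in general. The proof has two stages. First, hedgehog theory, Pesin theory and a ``tube argument'' show that the local stable and unstable manifolds of the saddles of $f_1$ have uniform geometry. Then the Green functions and the Koebe distortion theorem convert this geometry into hyperbolicity of $\jstar_1$.

\subsection{Expansivity}
We use only one consequence of the conjugacy.

\begin{defi}
The map $f$ is \emph{expansive around} a compact invariant set $\Lambda$, with constant $\delta>0$, if for all $x\in\Lambda$ and $y\in\cd$,
\[
\sup_{n\in\zz}\abs{f^n(x)-f^n(y)}\leq\delta\quad\Longrightarrow\quad x=y .
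\]
\end{defi}

Note that $y$ need not belong to $\Lambda$. It is classical that a diffeomorphism is expansive around any hyperbolic set \cite[Ch.~3]{Bowen}: such a point $y$ lies on both the local stable and the local unstable manifold of $x$, and these meet only at $x$.

In the holomorphic setting, converses are known when some uniform structure is given in advance. Bedford and Smillie \cite{BS8} obtained one for quasi-hyperbolic Hénon maps. Valenzuela-Henríquez \cite{VH} obtained one for partially hyperbolic sets, assuming forward expansivity along the center-unstable leaves.

\subsection{Results and outline}
In \S\ref{sec:criterion} we prove that a complex Hénon map is hyperbolic if and only if it is expansive around $\jstar$ (Theorem \ref{thm:criterion}), which answers Question \ref{q:main}. In \S\ref{sec:conjugacy} we deduce Conjecture \ref{conj:main} in full, for any Jacobian and any conjugating homeomorphism (Theorem \ref{thm:main}).

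The model for the proof is a fact in one variable. Suppose that $F$ is holomorphic near the disk $\{\abs{z}\leq\delta\}$, that its only zero there is a simple zero at the origin, and that $\abs{F}\geq\e$ on the boundary. Then $F$ has an inverse branch on $\{\abs{w}<\e\}$, so $\abs{F'(0)}\geq\e/\delta$ by the Schwarz lemma. The same argument works in every dimension, with the same constant. We apply it to the map whose zeros are the orbits of period $N$ near a given saddle orbit. Expansivity provides $\delta$ and $\e$ independent of the saddle and of $N$, and the resulting bound on the derivative implies uniform hyperbolicity.

Several ingredients have precedents. A degree one count followed by the Schwarz lemma is also the core of the tube argument of \cite{BD}, where it is applied to invariant curves. The description of hyperbolicity by the invertibility of an operator like $L_x$ below goes back to Mather \cite{Mather}. Lemma \ref{lem:boundary} is a standard reformulation of expansivity (compare \cite[Prop.~3.1]{Achigar}). The argument of \S\ref{subs:hyperbolic} is a linear variant of the one used by Osipov, Pilyugin and Tikhomirov \cite[Lemmas 6 and 7]{OPT} to derive hyperbolicity from Lipschitz periodic shadowing. All these steps are proved below. The step which appears to be new is Proposition \ref{prop:key}.

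Apart from textbook facts, we quote one result. As in \cite{BD}, it serves only to pass from $\jstar$ to $J$, once $\jstar$ has been shown to be hyperbolic.

\begin{thm}[Dujardin \cite{Dujardin}]\label{thm:saddle}
Let $f$ be a complex Hénon map, with arbitrary Jacobian. If $\jstar$ is a hyperbolic set, then $J=\jstar$.
\end{thm}

\section{An expansivity criterion for hyperbolicity}\label{sec:criterion}

\begin{thm}\label{thm:criterion}
A complex Hénon map $f$ is hyperbolic if and only if it is expansive around $\jstar$.
\end{thm}

The direct implication is the classical fact recalled above. For the rest of this section we assume that $f$ is expansive around $\jstar$ with constant $\delta$.

\subsection{Pseudo-orbits}
For a bounded sequence $u=(u_n)_{n\in\zz}$ in $\cd$, put $\norm{u}=\sup_n\abs{u_n}$, where $\abs{\cdot}$ is the Euclidean norm. For $x\in\jstar$, write $x_n=f^n(x)$ and define sequences $F_x(u)$ and $L_xu$ by
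\[
F_x(u)_n=x_n+u_n-f(x_{n-1}+u_{n-1}),\qquad (L_xu)_n=u_n-Df_{x_{n-1}}(u_{n-1}).
\]
Thus $F_x(u)=0$ exactly when $(x_n+u_n)$ is an orbit, and $L_x$ is the differential of $F_x$ at $0$. Expansivity says that
\begin{equation}\label{eq:unique}
F_x(u)=0\ \text{ and }\ \norm{u}\leq\delta\quad\Longrightarrow\quad u=0.
\end{equation}

\begin{lem}\label{lem:boundary}
There exists $\e>0$ such that $\norm{F_x(u)}\geq\e$ whenever $x\in\jstar$ and $\norm{u}=\delta$.
\end{lem}

\begin{proof}
Otherwise there are points $x^j\in\jstar$ and sequences $u^j$ with $\norm{u^j}=\delta$ and $\norm{F_{x^j}(u^j)}\to0$. Shifting $u^j$ and replacing $x^j$ by the corresponding iterate, we may assume that $|u^j_0|\geq\delta/2$. By a diagonal extraction, we may also assume that $x^j\to x\in\jstar$ and that $u^j_n\to u_n$ for each $n$. Then $F_x(u)=0$, $\norm{u}\leq\delta$ and $u_0\neq0$, contrary to \eqref{eq:unique}.
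\end{proof}

\subsection{The Schwarz lemma argument}
Recall that a proper holomorphic map between connected open subsets of $\cc^k$ has a degree: all regular values have the same number of preimages, and critical values have fewer \cite[\S 15.1]{Rudin}. In particular, \emph{if some regular value has exactly one preimage, then the map is biholomorphic}.

Set $C=\delta/\e$.

\begin{prop}\label{prop:key}
For every saddle periodic point $p$ and every sequence $u$ tending to $0$ as $\abs{n}\to\infty$,
\begin{equation}\label{eq:key}
\norm{u}\leq C\norm{L_pu}.
\end{equation}
\end{prop}

\begin{proof}
We first prove \eqref{eq:key} for periodic sequences. Let $N$ be any positive multiple of the period of $p$. Let $E\simeq\cc^{2N}$ be the space of $N$-periodic sequences, with the norm $\norm{\cdot}$, and let $B_r$ be its open ball of radius $r$ about $0$. Then $F=F_p$ is a polynomial map from $E$ to itself, and $F(0)=0$.

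Let $\Omega$ be the connected component of $B_\delta\cap F\inv(B_\e)$ containing $0$. By Lemma \ref{lem:boundary}, $F(\partial B_\delta)$ is disjoint from $B_\e$, so $F:\Omega\to B_\e$ is proper. By \eqref{eq:unique}, the only preimage of $0$ in $\Omega$ is $0$. Moreover $DF_0=L_p|_E$ is invertible: if $u\in E$ and $L_pu=0$, then $Df^N_p(u_0)=u_N=u_0$, which forces $u=0$ because $p$ is a saddle. Hence $F:\Omega\to B_\e$ is biholomorphic.

Its inverse $G$ maps $B_\e$ into $B_\delta$ and fixes $0$. For $w\in E$ and a linear form $\ell$ on $E$, both of norm $1$, the function $t\mapsto\ell(G(tw))$ maps the disk of radius $\e$ into the disk of radius $\delta$ and vanishes at $0$. The Schwarz lemma gives $\abs{\ell(DG_0(w))}\leq\delta/\e$. So $(L_p|_E)\inv=DG_0$ has norm at most $C$, which is \eqref{eq:key} for $u\in E$.

Now let $u$ be supported in $[-M,M]$, so that $L_pu$ is supported in $[-M,M+1]$. Choose $N>2M+2$ as above. Repeating $u$ with period $N$ has the effect of repeating $L_pu$ with period $N$, and changes neither norm. So \eqref{eq:key} holds for finitely supported sequences. The general case follows by truncation, since $L_p$ is a bounded operator.
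\end{proof}

\subsection{Uniform hyperbolicity}\label{subs:hyperbolic}
For a saddle point $p$, let $\Pi_p$ be the projection of $\cd$ onto the stable direction at $p$ along the unstable one. Fix an integer $m\geq2C^2+1$.

\begin{lem}\label{lem:uniform}
For every saddle periodic point $p$,
\begin{equation}\label{eq:uniform}
\norm{\Pi_p}\leq C,\qquad \norm{Df^m_p\,\Pi_p}\leq\tfrac12,\qquad \norm{Df^{-m}_p(I-\Pi_p)}\leq\tfrac12 .
\end{equation}
\end{lem}

\begin{proof}
Given $v\in\cd$, put
\[
u_n=Df^n_p\,\Pi_pv\quad (n\geq0),\qquad u_n=-Df^n_p(I-\Pi_p)v\quad(n<0),
\]
and $u'_n=(n+1)u_n$. Since $p$ is a saddle, $u$ decays exponentially in both directions, so Proposition \ref{prop:key} applies to $u$ and to $u'$. We have $(L_pu)_0=v$ and $(L_pu)_n=0$ for $n\neq0$, whence
\[
(L_pu')_n=u_n+n(L_pu)_n=u_n\quad\text{for all }n.
\]
Therefore $\norm{u}\leq C\abs{v}$ and $\norm{u'}\leq C\norm{u}\leq C^2\abs{v}$. The first bound gives $\abs{u_0}\leq C\abs{v}$, and the second gives $\abs{u_{\pm m}}\leq C^2\abs{v}/(m-1)\leq\abs{v}/2$. These are the three inequalities \eqref{eq:uniform}.
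\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
It remains to pass to the closure. Let $X\subset\jstar\times M_2(\cc)$ be the closure of the set of pairs $(p,\Pi_p)$, where $p$ ranges over the saddles. By Lemma \ref{lem:uniform}, $X$ is compact, so it projects onto $\jstar$. It is invariant under the homeomorphism
\[
(x,\Pi)\longmapsto\big(f(x),\,Df_x\,\Pi\,(Df_x)\inv\big).
\]
For each $(x,\Pi)\in X$, the matrix $\Pi$ is a projection of rank one, and \eqref{eq:uniform} holds with $(x,\Pi)$ in place of $(p,\Pi_p)$.

By invariance these inequalities can be iterated. For $k\geq0$, the map $Df^{km}_x$ multiplies lengths by at most $2^{-k}$ on $\operatorname{Im}\Pi$ and by at least $2^k$ on $\operatorname{Ker}\Pi$. The same holds for $Df^{-km}_x$ with the two lines exchanged. Hence $\operatorname{Im}\Pi$ is the set of vectors at $x$ with bounded forward orbit, and $\operatorname{Ker}\Pi$ is the set of those with bounded backward orbit. So $\Pi$ is determined by $x$, and it depends continuously on $x$ because $X$ is compact.

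Thus $E^s=\operatorname{Im}\Pi$ and $E^u=\operatorname{Ker}\Pi$ form a hyperbolic splitting over $\jstar$. By Theorem \ref{thm:saddle}, $J=\jstar$, and $f$ is hyperbolic.
\end{proof}

\subsection{Concluding remarks}

\subsubsection{}
Holomorphy entered the proof that $\jstar$ is hyperbolic only through Proposition \ref{prop:key}, and the dimension played no role. The same proof shows that if a holomorphic automorphism of $\cc^k$ is expansive around a compact invariant set $\Lambda$ in which hyperbolic periodic points are dense, then $\Lambda$ is a hyperbolic set.

\subsubsection{}
Expansivity of the restriction $f|_{\jstar}$ would not be enough in Theorem \ref{thm:criterion}. Indeed, some semi-parabolic Hénon maps are conjugate to hyperbolic ones on their Julia sets \cite{RT}.

\section{Topological invariance of hyperbolicity}\label{sec:conjugacy}

\begin{thm}\label{thm:main}
Let $f_0$ and $f_1$ be complex Hénon maps, with $f_0$ hyperbolic. If some homeomorphism $\phi:N_0\to N_1$ between neighborhoods of $J_0=\jstar_0$ and $\jstar_1$ conjugates $f_0$ to $f_1$, then $f_1$ is hyperbolic.
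\end{thm}

Put $\psi=\phi\inv$, and choose $r>0$ such that the closed $r$-neighborhood $V$ of $\jstar_1$ is contained in $N_1$. On the compact set $V$ the map $\psi$ is injective and uniformly continuous, and it sends orbit segments of $f_1$ contained in $V$ to orbit segments of $f_0$.

\subsection{Saddle points}

\begin{lem}\label{lem:inclusion}
We have $\psi(\jstar_1)\subset J_0$.
\end{lem}

\begin{proof}
By continuity it suffices to show that $q=\psi(p)$ belongs to $J_0$ when $p$ is a saddle of $f_1$. If $N$ is the period of $p$, then $f_0^N(q)=q$. Choose a point $y\neq p$ on the local unstable manifold of $p$, close enough to $p$ that its backward orbit stays in $V$. The points $z_k=\psi(f_1^{-kN}(y))$ converge to $q$, whereas $f_0^{kN}(z_k)=\psi(y)\neq q$ for all $k\geq 0$. So the forward iterates of $f_0$ are not equicontinuous at the periodic point $q$, and $q\in J_0^+$. The same argument with the stable manifold gives $q\in J_0^-$.
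\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Since $J_0$ is a hyperbolic set, $f_0$ is expansive around it, with some constant $\delta_0$. Choose $0<\delta\leq r$ such that points of $V$ at distance at most $\delta$ have images under $\psi$ at distance at most $\delta_0$.

Suppose that $x\in\jstar_1$ and that $\abs{f_1^n(x)-f_1^n(y)}\leq\delta$ for all $n\in\zz$. Both orbits lie in $V$, so $\abs{f_0^n(\psi(x))-f_0^n(\psi(y))}\leq\delta_0$ for all $n\in\zz$. By Lemma \ref{lem:inclusion}, $\psi(x)\in J_0$. Hence $\psi(x)=\psi(y)$, and $x=y$. Thus $f_1$ is expansive around $\jstar_1$, and it is hyperbolic by Theorem \ref{thm:criterion}. \qed

\end{document}
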